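\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\title[Unit Distances in High Dimensions]{Euclidean Ramsey Theory for Unit Distances in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A central problem of Euclidean Ramsey theory asks how many colors are needed to color $d$-dimensional space so that no two points at distance one have the same color. The answer is known to be at most $(3\sqrt3/2+o(1))^d$, where $3\sqrt3/2=2.598\ldots$, while the recent solution of the double-cap conjecture gives the lower bound $(\sqrt2-o(1))^d$. We show that more than $2.447^d$ colors are needed when $d$ is large. The bound comes from a structure theorem: up to a factor $e^{o(d)}$, the largest density of a set avoiding distance one is attained by a union of blocks of diameter less than one at mutual distances greater than one. It follows that the base $3\sqrt3/2$ is optimal unless kissing numbers exceed the classical random lower bound by an exponential factor. It also follows that, for large $d$, every red--blue coloring with no red pair at distance one contains a blue translate of every configuration with at most $2.447^d$ points. Our proofs combine Fourier analysis, optimal transport, and analytic continuation along the Ornstein--Uhlenbeck semigroup. The passage to nonmeasurable colorings uses OpenAI's theorem on rotation-invariant measures.
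\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\E^d$ denote $d$-dimensional Euclidean space, and let $\ell_m$ consist of $m$ collinear points with consecutive distances one. The chromatic number $\chi(\E^d)$ is the least number of colors in a coloring of $\E^d$ with no monochromatic $\ell_2$. Call a measurable set \emph{avoiding} if no two of its points are at distance one. Write $m_1(\E^d)$ for the supremum, over avoiding sets $A$, of the upper density
\[
\limsup_{T\to\infty}\frac{|A\cap[-T,T]^d|}{(2T)^d}.
\]
This paper concerns the exponential behavior of these two quantities as $d\to\infty$.

\subsection{Colorings}

Larman and Rogers proved $\chi(\E^d)\le(3+o(1))^d$ in 1972 \cite{LR}. Hoffman recently lowered the base to $3\sqrt3/2$ \cite{Hoffman}; see also Davies \cite{Davies2}. The first exponential lower bound, with base $1.207$, is due to Frankl and Wilson \cite{FW}, and Raigorodskii raised the base to $1.239$ \cite{Rai}. Bachoc, Passuello, and Thiery proved $m_1(\E^d)\le(1.268+o(1))^{-d}$ \cite{BPT}. The double-cap conjecture was proved by Ibiapina, Gomes, Pio, Belo, and Ferreira \cite{Cap}. Averaging it over spheres of radius $1/\sqrt2$ gives $m_1(\E^d)\le(\sqrt2-o(1))^{-d}$. (The bibliography of \cite{Davies2} lists one further recent paper on upper bounds for $m_1$, which we were unable to consult.)

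Until this year, upper bounds for $m_1$ said nothing about nonmeasurable colorings. This changed with OpenAI's proof that $\chi(\E^2)\ge6$ \cite{OpenAI}, whose transfer from arbitrary to measurable colorings was carried to higher dimensions in \cite{Davies1,KKV,HHL}. Our first result brings the lower bound close to the upper bound.

\begin{theorem}\label{thm:main}
For all sufficiently large $d$,
\[
\chi(\E^d)>2.447^d\qquad\text{and}\qquad m_1(\E^d)<2.447^{-d}.
\]
\end{theorem}

Larman and Rogers made a conjecture about avoiding subsets of the unit ball that would have implied $m_1(\E^d)\le2^{-d}$. That conjecture is false \cite{OV19}. By Theorem~\ref{thm:main}, the bound $2^{-d}$ nevertheless holds in high dimensions, with an exponential margin.

\begin{table}[htbp]
\centering
\small
\begin{tabular}{@{}lll@{}}
\toprule
Bound for $\chi(\E^d)$ & Base & Source\\
\midrule
lower & $1.207$ & \cite{FW}\\
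lower & $1.239$ & \cite{Rai}\\
lower & $1.268$ & \cite{BPT}, with the transfer\\
lower & $1.414$ & \cite{Cap}, with the transfer\\
lower & $2.447$ & Theorem~\ref{thm:main}\\
\addlinespace
upper & $2.598\ldots$ & \cite{Hoffman,Davies2}\\
upper & $3$ & \cite{LR}\\
\bottomrule
\end{tabular}
\caption{Exponential bounds for the chromatic number.}
\end{table}

\subsection{Block sets}

A \emph{block set} is a union of measurable sets, its \emph{blocks}, such that points in the same block are at distance less than one and points in different blocks are at distance greater than one. Let $b(\E^d)$ be the supremum of the upper densities of block sets. Clearly $b(\E^d)\le m_1(\E^d)$. Keleti, Matolcsi, de Oliveira Filho, and Ruzsa used the Brunn--Minkowski inequality to show that block sets have density less than $2^{-d}$ \cite{KMOR}. A general avoiding set has no evident decomposition of this kind. We show that, on the exponential scale, nothing is lost by considering only block sets.

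\begin{theorem}\label{thm:block}
As $d\to\infty$,
\[
m_1(\E^d)=e^{o(d)}\,b(\E^d)\qquad\text{and}\qquad \chi(\E^d)=e^{o(d)}/\,b(\E^d).
\]
\end{theorem}

This turns the coloring problem into a packing problem. Let $M(d,\theta)$ be the largest number of unit vectors in $\R^d$ with pairwise angles at least $\theta$. The kissing number is $\tau_d=M(d,\pi/3)$. The classical lower bound is $\tau_d\ge(2/\sqrt3-o(1))^d$ \cite{Wyner}, and no exponential improvement of it is known to us.

\begin{theorem}\label{thm:codes}
For every fixed $\theta\in(0,\pi/2]$,
\[
\chi(\E^d)\ge\frac{\bigl(1+\csc(\theta/2)-o(1)\bigr)^d}{M(d+1,\theta)}.
\]
In particular, if $\tau_d=(2/\sqrt3+o(1))^d$, then $\chi(\E^d)=(3\sqrt3/2+o(1))^d$.
\end{theorem}

The elementary fact $M(d+1,\pi/2)=2d+2$ \cite{Rankin} already gives the base $1+\sqrt2$. The base in Theorem~\ref{thm:main} comes from the Kabatiansky--Levenshtein bound.

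\subsection{Lines and other configurations}

We write $\E^d\to(X,Y)$ when every red--blue coloring of $\E^d$ has a red congruent copy of $X$ or a blue congruent copy of $Y$. Hoff, Hu, and Liu proved $\E^2\to(\ell_2,\ell_7)$ and several related statements in low dimensions \cite{HHL}. In high dimensions, the largest $m$ with $\E^d\to(\ell_2,\ell_m)$ grows exponentially \cite{Szlam,CF}. The lower bound is Szlam's, and it is governed by the chromatic number. We therefore obtain the following.

\begin{theorem}\label{thm:blue}
For all sufficiently large $d$, we have $\E^d\to(\ell_2,K)$ for every $K\subset\E^d$ with at most $2.447^d$ points, and the blue copy can be taken to be a translate. In particular, $\E^d\to(\ell_2,\ell_m)$ for $m\le2.447^d$.
\end{theorem}

\subsection{Methods}

We outline how a dense avoiding set $A$ is converted into a block set. The Fourier method of \cite{OV10,HHL} uses the vanishing of a pair correlation at distance one. We observe that this correlation vanishes to order about $d/2$. As a result, two independent random points of $A$ whose laws are not too concentrated almost never have squared distance in a fixed window $[1-\eta,1+\eta]$.

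Next we cut a large part of $A$ into pieces, each of nearly the largest volume that $A$ has in a ball of radius $1/\sqrt2$. We arrange that the distance between random points of two given pieces is concentrated. Any two pieces are then \emph{close} or \emph{far}, according to the side of the window on which this distance lies. This describes only typical pairs of points, whereas a block set requires information about all pairs.

To bridge the difference, we parametrize each piece by a Gaussian vector using Brenier's map. The Ornstein--Uhlenbeck semigroup then deforms an independent pair of points into any prescribed coupling. The moments of the squared distance are analytic along the deformation, and this prevents the distance from jumping across the window. Replacing each piece by a set of conditional means, we obtain clusters of almost the same volume for which the close--far alternative holds for \emph{every} pair of points. Finally, the maximality of the pieces shows that each cluster is close to few others, so a large subfamily forms a block set.

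The bound for $m_1$ and the first assertion of Theorem~\ref{thm:block} use only published results. The lower bounds for $\chi$, and Theorem~\ref{thm:blue}, also use one theorem from the preprint \cite{OpenAI}, stated below as Theorem~\ref{thm:rigidity}.

\section{Fourier analysis and transport}\label{sec:tools}

We write $B(x,r)$ for a closed ball, $V_d$ for the volume of the unit ball, and $\gamma$ for both the standard Gaussian measure on $\R^d$ and its density. Recall that $dV_d^{2/d}\to2\pi e$.

\subsection{Distances close to one}

\begin{lemma}\label{lem:window}
Let $d\ge4$, let $A\subset\R^d$ be compact and avoiding, and let $f,f'\in L^2(\R^d)$ be nonnegative and vanish outside $A$. For $0<\eta\le1/2$,
\[
\iint_{\left||x-x'|^2-1\right|\le\eta}f(x)f'(x')\,dx\,dx'
\le2dV_d\,\eta^{\lfloor d/2\rfloor}\|f\|_2\|f'\|_2 .
\]
\end{lemma}

\begin{proof}
Normalize $\|f\|_2=\|f'\|_2=1$. The normalized surface measure $\sigma$ of the unit sphere has Fourier transform $\Omega_d(|\xi|)$, where
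\[
\Omega_d(u)=\Gamma(d/2)\sum_{j\ge0}\frac{(-1)^j(u/2)^{2j}}{j!\,\Gamma(j+d/2)},\qquad|\Omega_d|\le1 .
\]
By Plancherel's theorem there is a complex measure $\lambda$ of total variation at most one such that
\[
H(s):=s^{d/2-1}\iint f(x)f'(x+\sqrt s\,e)\,d\sigma(e)\,dx
=\int s^{d/2-1}\Omega_d(\sqrt s\,|\xi|)\,d\lambda(\xi).
\]
Differentiating the series gives
\[
\partial_s\bigl[s^{d/2-1}\Omega_d(\sqrt s\,u)\bigr]=(d/2-1)\,s^{d/2-2}\,\Omega_{d-2}(\sqrt s\,u).
\]
We apply this $k=\lfloor d/2\rfloor-1$ times, ending with $\Omega_2$ or $\Omega_3$. All the derivatives are bounded uniformly in $u$. Hence $H$ is of class $C^k$, and $|H^{(k)}|\le2(k+1)!$ on $[1/2,3/2]$.

The set of distances in $A$ is compact and omits $1$, so $H$ vanishes in a neighborhood of $1$. Taylor's theorem gives $|H(s)|\le2(k+1)|s-1|^k$ on $[1/2,3/2]$. In polar coordinates the integral in the lemma equals $\frac12dV_d\int_{1-\eta}^{1+\eta}H(s)\,ds$, which is at most $2dV_d\eta^{k+1}$.
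\end{proof}

\subsection{Regular measures}

Fix $\eps>0$. Call a probability measure \emph{regular}, with center $m$ and radius $r$, if it is supported in $B(m,r)$ and a random point $X$ with this law satisfies
\begin{equation}\label{eq:regular}
\Pb\bigl(|X-m|^2\le r^2-\beta\bigr)\le e^{-\eps\beta d},\qquad
\Pb\bigl(\langle X-m,e\rangle\ge\beta\bigr)\le e^{-\eps\beta^2d}
\end{equation}
for all $\beta>0$ and all unit vectors $e$.

\begin{lemma}\label{lem:regular}
Let $\mu$ be a finite nonzero measure supported in a ball of radius $R$. There is a ball $B=B(m,r)$ with $r\le R$ and $\mu(B)\ge e^{-\eps R^2d}\mu(\R^d)$ such that the normalized restriction of $\mu$ to $B$ is regular with center $m$ and radius $r$.
\end{lemma}

\begin{proof}
Choose $m$ and $r\ge0$ to maximize the upper semicontinuous function $\mu(B(m,r))e^{-\eps r^2d}$. Comparison with the given ball proves the bounds for $r$ and $\mu(B)$. Comparison with $B(m,\sqrt{r^2-\beta})$ proves the first part of \eqref{eq:regular}. The cap $\{x\in B:\langle x-m,e\rangle\ge\beta\}$ is empty if $\beta>r$. Otherwise it lies in $B(m+\beta e,\sqrt{r^2-\beta^2})$, which proves the second part.
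\end{proof}

Let $X,X'$ be independent with regular laws, centers $m,m'$ with $|m-m'|\le3$, and radii $r,r'\le2$. Expand $|X-X'|^2$ about the centers and apply \eqref{eq:regular} to each term, conditioning on $X'$ for the term $\langle X-m,X'-m'\rangle$. For every $\beta>0$ this gives
\begin{equation}\label{eq:conc}
\Pb\Bigl(\bigl||X-X'|^2-(|m-m'|^2+r^2+r'^2)\bigr|\ge\beta\Bigr)\le8e^{-cd},
\qquad c=c(\eps,\beta)>0.
\end{equation}

\subsection{Gaussian parametrizations}

Let $U\subset\R^d$ be bounded and measurable, with $|U|>0$. By Brenier's theorem \cite{Brenier}, there is a convex function $\varphi$ whose gradient $T$ pushes $\gamma$ forward to the uniform probability measure on $U$. After a change on a null set, $T$ takes values in $U$. By \cite[Theorem~4.4]{McCann}, the absolutely continuous part $D^2\varphi$ of the distributional Hessian satisfies
\begin{equation}\label{eq:MA}
\det D^2\varphi(g)=|U|\,\gamma(g)\qquad\text{for almost every }g .
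\end{equation}
For $g\in\R^d$ and $0\le s<1$, put $X_s(g)=T(sg+\sqrt{1-s^2}\,G)$, where $G$ is a standard Gaussian vector.

\begin{lemma}\label{lem:gauss}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The point $X_s(g)$ has a density $p_{s,g}$ with respect to the uniform probability measure on $U$. With norms taken in $L^2$ of that measure,
\[
\int\|p_{s,g}\|^2\,d\gamma(g)\le(1-s^2)^{-d}.
\]
\item For $0<t<1$, the map $y(g)=\Ex X_t(g)$ pushes $\gamma$ forward to a measure whose Lebesgue density is at most $\bigl(te^{-(1-t^2)/2}\bigr)^{-d}/|U|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The density of $sg+\sqrt{1-s^2}\,G$ with respect to $\gamma$ is the Mehler kernel, whose square has integral $(1-s^2)^{-d}$ against $\gamma\otimes\gamma$. Pushing forward by $T$ replaces a density by a conditional expectation, which does not increase its $L^2$ norm. This proves (i).

The map $y$ is smooth. The distributional Hessian of $\varphi$ is a positive semidefinite matrix of measures, so
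\[
Dy(g)\succeq t\,\Ex D^2\varphi(tg+\sqrt{1-t^2}\,G).
\]
By concavity of $\log\det$ and \eqref{eq:MA},
\begin{align*}
\log\det Dy(g)&\ge d\log t+\log|U|+\Ex\log\gamma(tg+\sqrt{1-t^2}\,G)\\
&\ge d\log t+\log|U|+\log\gamma(g)-\tfrac12(1-t^2)d .
\end{align*}
In particular $Dy$ is positive definite everywhere, so $y$ is injective. The change of variables formula gives (ii).
\end{proof}

\subsection{Antipodal couplings}

We use the entropic form of the Blaschke--Santal\'o inequality due to Fathi \cite{Fathi}. It states that if $\mu,\mu'$ are probability measures on $\R^d$ and $\mu$ has mean zero, then
\begin{equation}\label{eq:fathi}
W_2(\mu,\mu')^2\le2\operatorname{Ent}(\mu\mid\gamma)+2\operatorname{Ent}(\mu'\mid\gamma).
\end{equation}
Here $W_2$ is the quadratic Wasserstein distance and $\operatorname{Ent}$ is relative entropy. Write $\Var\kappa=\int|y-b|^2d\kappa(y)$ for a probability measure $\kappa$ with mean $b$.

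\begin{lemma}\label{lem:santalo}
Let $\kappa,\kappa'$ be compactly supported probability measures with densities at most $1/(\rho^dV_d)$, and let $b$ be the mean of $\kappa$. If $|y-y'|\le\Delta$ for all $y,y'$ in their respective supports, then
\[
\int|y'-b|^2\,d\kappa'(y')\le\Delta^2-3\rho^2\cdot\frac{dV_d^{2/d}}{2\pi e}.
\]
\end{lemma}

\begin{proof}
Suppose $\mu,\mu'$ are compactly supported, have mean zero, and have densities at most $(2\pi e)^{-d/2}$. Then $\operatorname{Ent}(\mu\mid\gamma)\le\frac12\Var\mu-\frac d2$, and likewise for $\mu'$. By \eqref{eq:fathi}, they have a coupling $(Z,Z')$ with $\Ex\langle Z,Z'\rangle\ge d$.

Put $q=\rho^2dV_d^{2/d}/(2\pi e)$, and let $b'$ be the mean of $\kappa'$. After centering, rescaling, and reflecting one of the measures, we get a coupling $(Y,Y')$ of $\kappa,\kappa'$ with $\Ex\langle Y-b,Y'-b'\rangle\le-q$. Taking $\kappa'=\kappa$ and using Cauchy--Schwarz also shows that $\Var\kappa\ge q$. Thus
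\[
\Delta^2\ge\Ex|Y-Y'|^2\ge|b-b'|^2+\Var\kappa'+3q,
\]
and $|b-b'|^2+\Var\kappa'$ is the integral in the lemma.
\end{proof}

\section{Densities of block sets}\label{sec:blocks}

The upper bound combines the Brunn--Minkowski argument of \cite{KMOR} with Blichfeldt's idea of letting enlarged bodies overlap with controlled multiplicity \cite{Blichfeldt}.

\begin{proposition}\label{prop:upper}
For $0<\theta\le\pi/2$, we have $b(\E^d)\le M(d+1,\theta)\,(1+\csc(\theta/2))^{-d}$.
\end{proposition}

\begin{proof}
Put $R=\frac12\csc(\theta/2)$, and let $C^+$ be the open $R$-neighborhood of a block $C$. The isodiametric inequality gives $|C|\le2^{-d}V_d$. The Brunn--Minkowski inequality then gives $|C^+|\ge(1+2R)^d|C|$.

If a point lies in $k$ of the sets $C^+$, then some ball of radius $R$ contains $k$ points at mutual distances greater than one. Lifting them vertically to a hemisphere of radius $R$ in $\R^{d+1}$ does not decrease distances, so $k\le M(d+1,\theta)$. Now sum over the blocks that meet $[-T,T]^d$ and let $T\to\infty$.
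\end{proof}

We also need a lower bound. Its constant is that of Hoffman and Davies \cite{Hoffman,Davies2}, and we include a short proof of the form that we use.

\begin{proposition}\label{prop:lower}
There is an absolute constant $c>0$ such that $b(\E^d)\ge cd^{-1/2}(3\sqrt3/2)^{-d}$ for $d\ge2$.
\end{proposition}

\begin{proof}
Take a Poisson process of intensity $\lambda$. For distinct points $p,q$ of the process, let $e_{pq}=(q-p)/|q-p|$, and define
\[
C_p=\bigl\{x:|x-p|<\tfrac12\text{ and }2\langle x-p,e_{pq}\rangle<|q-p|-1\text{ for all }q\ne p\bigr\}.
\]
If $x\in C_p$ and $x'\in C_q$, then $\langle x'-x,e_{pq}\rangle>1$. So the $C_p$ are the blocks of a block set.

A point $p+y$ with $|y|<1/2$ lies in $C_p$ exactly when no other point of the process lies in $p+S_y$, where $S_y=\{w\ne0:|w|\le1+2\langle y,w/|w|\rangle\}$. Since $\max_\phi(1+\cos\phi)\sin\phi=3\sqrt3/4$, the set $S_y$ lies in a cylinder of length $3$ and radius $3\sqrt3/4$. Let $1/\lambda=3V_{d-1}(3\sqrt3/4)^{d-1}$ be the volume of this cylinder. By Mecke's formula, each point of space is covered with probability at least $\lambda2^{-d}V_d/e$. By Fatou's lemma, some realization has at least this upper density. Finally, $V_{d-1}/V_d=O(\sqrt d)$.
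\end{proof}

\section{From avoiding sets to clusters}\label{sec:clusters}

This section and the next prove the following form of the structure theorem.

\begin{proposition}\label{prop:structure}
For every $0<\eps\le10^{-3}$ there is $\eta'\in(0,1/2)$ with the following property. For all large $d$ there is a block set in $\R^d$, periodic under $L'\mathbb Z^d$ for some $L'\le3d^2$, whose density is at least $(1-4\eps)^dm_1(\E^d)$ and whose blocks have diameters at most $1-\eta'$ and mutual distances at least $1+\eta'$.
\end{proposition}

Fix $\eps$, choose $t\in(0,1)$ with $te^{-(1-t^2)/2}\ge1-\eps$, and put
\[
\eta=\frac{(1-t^2)^2}{256},\qquad L=d^2 .
\]
Throughout, $d$ is large in terms of $\eps$, and all $o(1)$ terms refer to $d\to\infty$ with $\eps$ fixed. By averaging over cubes and by inner regularity, there is a compact avoiding set $A\subset[0,L]^d$ with
\[
|A|=a^dL^d\ge\tfrac12m_1(\E^d)L^d .
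\]
Since $2/(3\sqrt3)>0.384$, Proposition~\ref{prop:lower} gives $a\ge0.38$.

\subsection{Pieces of maximal volume}

\begin{lemma}\label{lem:pieces}
There are a number $\rho\ge0.19$ and disjoint measurable sets $U_1,\ldots,U_N\subset A$ such that, with $v=\rho^dV_d$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $N\ge|A|/(12dv)$, and $|U_i|\ge e^{-\eps d/2}v$ for every $i$;
\item every ball of radius $1/\sqrt2$ meets $\bigcup_iU_i$ in volume at most $2v$;
\item the uniform measure on $U_i$ is regular, with some center $m_i$ and some radius $r_i\le1/\sqrt2$.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as at least half of $A$ remains, choose a ball of radius $1/\sqrt2$ that meets the remainder in the largest possible volume, and remove the intersection. The volumes removed are nonincreasing and at most $V_d$. By averaging over the center, each is at least
\[
\tfrac12|A|\,2^{-d/2}V_d\,(L+2)^{-d}\ge(a/2)^dV_d .
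\]
These volumes fall into at most $3d$ dyadic ranges, so the parts in one range have total volume at least $|A|/(6d)$.

Keep only those parts, and let $v$ be the least of their volumes. They all have volume at most $2v$, which gives the bound for $N$. They were all present when the first of them was chosen, which gives (ii). Apply Lemma~\ref{lem:regular} to Lebesgue measure on each part to obtain $U_i$.
\end{proof}

In particular $|U_i|\ge8^{-d}V_d$. Put $D_{ij}=|m_i-m_j|^2+r_i^2+r_j^2$. If $X,X'$ are independent and uniform on $U_i,U_j$, then Lemma~\ref{lem:window} gives
\[
\Pb\bigl(\bigl||X-X'|^2-1\bigr|\le\eta\bigr)\le2d\,\eta^{\lfloor d/2\rfloor}8^d=o(1).
\]
Comparing this with \eqref{eq:conc}, we conclude that
\begin{equation}\label{eq:gap}
|D_{ij}-1|>\eta/2\qquad\text{for all }i,j .
\end{equation}
Call $i$ and $j$ \emph{close} if $D_{ij}<1$ and \emph{far} otherwise. Set $\sigma_{ij}=-1$ for close pairs and $\sigma_{ij}=1$ for far pairs. Every index is close to itself, because $D_{ii}=2r_i^2\le1$.

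\subsection{Analytic continuation}

Let $T_i$ be the Brenier map of $U_i$. Give $\Xi=\{1,\ldots,N\}\times\R^d$ the probability measure $\nu$ that is the product of the uniform measure and $\gamma$. For $\alpha=(i,g)$ and $0\le s<1$, define the random point
\[
X_s(\alpha)=T_i\bigl(sg+\sqrt{1-s^2}\,G\bigr)\in U_i .
\]
For $\alpha=(i,g)$ and $\alpha'=(j,g')$, use independent copies of $G$ and put
\[
Y_s=Y_s(\alpha,\alpha')=\sigma_{ij}\bigl(|X_s(\alpha)-X_s(\alpha')|^2-1\bigr).
\]
Thus $Y_s>0$ means that the two points are on the expected side of distance one.

A \emph{partial coupling} is a Borel measure $\pi$ on $\Xi\times\Xi$ whose two marginals are at most $\nu$ and which is concentrated on pairs with $|m_i-m_j|\le3$. No other restriction is placed on $\pi$. We write $\Pb_\pi(\cdot)=\int\Pb(\cdot)\,d\pi(\alpha,\alpha')$.

\begin{proposition}\label{prop:continuation}
Uniformly over partial couplings $\pi$, we have $\Pb_\pi(Y_t\le\eta)=o(1)$.
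\end{proposition}

\begin{proof}
Fix an arbitrary partial coupling in each dimension. Call $s\in[0,t]$ \emph{good} if $\Pb_\pi(Y_s\le\eta)\to0$. We must show that $t$ is good.

\emph{Step 1: the window.} Let $p_{s,\alpha}$ be the density in Lemma~\ref{lem:gauss}(i). By Cauchy--Schwarz and the bound on the marginals of $\pi$,
\begin{equation}\label{eq:chi}
\int\|p_{s,\alpha}\|\,\|p_{s,\alpha'}\|\,d\pi\le(1-s^2)^{-d}.
\end{equation}
The Lebesgue density of $X_s(\alpha)$ has $L^2$ norm $\|p_{s,\alpha}\|/|U_i|^{1/2}$. For $0\le s\le t$, Lemma~\ref{lem:window} therefore gives
\[
\Pb_\pi(|Y_s|\le\eta)\le2d\,\eta^{\lfloor d/2\rfloor}8^d(1-t^2)^{-d}\le2d\,\eta^{-1/2}2^{-d}.
\]
Hence $s$ is good as soon as $\Pb_\pi(Y_s\le0)\to0$.

\emph{Step 2: small $s$.} By \eqref{eq:conc} and \eqref{eq:gap}, we have $\Pb(Y_0\le0)\le8e^{-cd}$ whenever $|m_i-m_j|\le3$, where $c>0$ depends only on $\eps$. Cauchy--Schwarz and \eqref{eq:chi} give
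\[
\Pb_\pi(Y_s\le0)\le(1-s^2)^{-d}(8e^{-cd})^{1/2}.
\]
So every point of $[0,s_0]$ is good, for some fixed $s_0$ with $0<s_0\le\min\{t,(1-t)/2\}$.

\emph{Step 3: analyticity.} For $x\in U_i$, put $\hat x=(1,x-m_i,|x-m_i|^2)\in\R^{d+2}$, so that $|\hat x|^2\le2$. Let $x'\in U_j$ with $|m_i-m_j|\le3$. Expanding the square shows that
\[
\sigma_{ij}(|x-x'|^2-1)=\langle Q_{ij}\hat x,\hat x'\rangle
\]
for a matrix $Q_{ij}$ of operator norm at most $24$. In particular $|Y_s|\le48$.

Let $\Phi_k(i,g)$ be the $k$th tensor power of $\hat x$ at $x=T_i(g)$. Let $P_s$ be the Ornstein--Uhlenbeck operator in the variable $g$, so $P_s\Phi(i,g)=\Ex\,\Phi(i,sg+\sqrt{1-s^2}\,G)$. Then
\begin{equation}\label{eq:moments}
\int\Ex\,Y_s^k\,d\pi=\int\bigl\langle Q_{ij}^{\otimes k}P_s\Phi_k(\alpha),\,P_s\Phi_k(\alpha')\bigr\rangle\,d\pi .
\end{equation}
The operator $P_s$ multiplies the Hermite component of degree $n$ by $s^n$. Thus $s\mapsto P_s\Phi_k$ extends analytically to the complex disk $|s|<1$, as a function with values in vector-valued $L^2(\nu)$, and its norm there is at most $2^{k/2}$. Extend the pairing bilinearly. By Cauchy--Schwarz and the bound on the marginals, \eqref{eq:moments} extends to an analytic function on the disk bounded by $48^k$. Summing the exponential series, we find that for each $\lambda>0$ the function
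\[
F_\lambda(s)=\int\Ex\,e^{-\lambda Y_s}\,d\pi
\]
extends analytically to the disk, with $|F_\lambda|\le e^{48\lambda}$. This bound does not depend on $d$.

\emph{Step 4: propagation.} Suppose that every point of $[0,s_1]$ is good, where $s_0\le s_1<t$. Fix $\lambda$. For $s$ in the segment $J=[s_1-s_0,s_1]$,
\[
0\le F_\lambda(s)\le e^{-\lambda\eta}+e^{48\lambda}\,\Pb_\pi(Y_s\le\eta)=e^{-\lambda\eta}+o(1).
\]
By Cauchy's estimates, the functions $F_\lambda$ are equicontinuous on $J$ as $d$ varies. So $F_\lambda\le2e^{-\lambda\eta}$ on all of $J$ when $d$ is large.

Let $\omega(s)$ be the harmonic measure of $J$ in the slit disk $\{|s-s_1|<1-t\}\setminus J$. The two-constants theorem \cite[Section~4.3]{Ransford} gives
\[
|F_\lambda(s)|\le2\exp\bigl(-\lambda\eta\,\omega(s)+48\lambda(1-\omega(s))\bigr).
\]
We have $\omega(s)\to1$ as $s\downarrow s_1$, and the shape of the slit disk does not depend on $s_1$. Hence there is $\delta>0$, independent of $s_1$, $\lambda$, and $d$, such that the right side is at most $2e^{-\lambda\eta/2}$ for $s_1<s\le s_1+\delta$. For these $s$,
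\[
\limsup_{d\to\infty}\Pb_\pi(Y_s\le0)\le\limsup_{d\to\infty}F_\lambda(s)\le2e^{-\lambda\eta/2}.
\]
Let $\lambda\to\infty$. By Step 1, every point of $[0,\min\{s_1+\delta,t\}]$ is good. After finitely many repetitions we reach $t$.
\end{proof}

\subsection{Conditional means}

For $\alpha\in\Xi$, put
\[
y(\alpha)=\Ex X_t(\alpha),\qquad w(\alpha)=\Ex|X_t(\alpha)-y(\alpha)|^2 .
\]
Both functions are continuous. For $\alpha=(i,g)$ we have $y(\alpha)\in B(m_i,r_i)\cap[0,L]^d$ and $w(\alpha)\le r_i^2\le1/2$. Moreover,
\begin{equation}\label{eq:mean}
\Ex\,Y_t(\alpha,\alpha')=\sigma_{ij}\bigl(|y(\alpha)-y(\alpha')|^2+w(\alpha)+w(\alpha')-1\bigr).
\end{equation}
Call $(\alpha,\alpha')$ \emph{bad} if \eqref{eq:mean} is less than $\eta/2$.

\begin{lemma}\label{lem:cover}
There is a Borel set $\Xi_0\subset\Xi$ with $\nu(\Xi_0)=1-o(1)$ that contains no bad pair.
\end{lemma}

\begin{proof}
A bad pair has $|m_i-m_j|\le3$. This is clear if $i,j$ are close, and if they are far it follows from $|y(\alpha)-y(\alpha')|^2<1+\eta/2$. Since $|Y_t|\le48$, a bad pair has $\Pb(Y_t\le\eta)\ge\eta/100$. By Proposition~\ref{prop:continuation}, every partial coupling concentrated on bad pairs has total mass $o(1)$.

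The set of bad pairs is open. It misses the diagonal, because $2w(\alpha)\le D_{ii}<1-\eta/2$ by \eqref{eq:gap}. It is therefore a countable union of products $O_k\times O_k'$ with $O_k,O_k'$ open and disjoint.

We go through $k=1,2,\ldots$, deleting sets from $\Xi$. At stage $k$, compare the remaining parts of $O_k$ and $O_k'$. Delete all of the one with smaller measure, together with a subset of the other having the same measure. Denote the deleted sets by $S_k\subset O_k$ and $S_k'\subset O_k'$. The final remainder $\Xi_0$ contains no bad pair. The measure
\[
\pi=\sum_{k:\ \nu(S_k)>0}\frac{\nu|_{S_k}\otimes\nu|_{S_k'}}{\nu(S_k)}
\]
is a partial coupling concentrated on bad pairs, and $\nu(\Xi\setminus\Xi_0)$ is twice its mass.
\end{proof}

Put $\rho_*=(1-2\eps)\rho$, so that $\rho_*\ge0.18$.

\begin{proposition}\label{prop:clusters}
There are a set $I$ of at least $\eta N/10$ indices, a number $\Delta\in(0,1]$, compact sets $C_i\subset[0,L]^d$, and probability measures $\kappa_i$ on $C_i$ \textup($i\in I$\textup) with the following properties.
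\begin{enumerate}[label=\textup{(\alph*)}]
\item Each $\kappa_i$ has density at most $1/(\rho_*^dV_d)$. In particular $|C_i|\ge\rho_*^dV_d$.
\item For all $y\in C_i$ and $y'\in C_j$, we have $|y-y'|^2\le\Delta^2-\eta/2$ if $i,j$ are close, and $|y-y'|^2\ge\Delta^2+\eta/4$ if they are far.
\item $\sum_{i\in I}\kappa_i(B)\le e^{\eps d}$ for every ball $B$ of radius $r_*$, where $r_*^2=\Delta^2/2-\eta/5$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the pigeonhole principle, there is $h\in[0,1/2]$ such that
\[
\Xi_1=\{\alpha\in\Xi_0:h\le w(\alpha)\le h+\eta/8\}
\]
has measure at least $\eta/5$. Let $I$ be the set of $i$ for which the section of $\Xi_1$ over $i$ has Gaussian measure greater than $\eta/10$. Then $|I|\ge\eta N/10$. For $i\in I$, choose a compact subset $E_i$ of this section with $\gamma(E_i)\ge\eta/10$. Let $C_i$ be the image of $E_i$ under $y(i,\cdot)$, and let $\kappa_i$ be the image of the normalized restriction of $\gamma$ to $E_i$.

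By Lemmas~\ref{lem:gauss}(ii) and~\ref{lem:pieces}(i), the density of $\kappa_i$ is at most $10\eta^{-1}(1-\eps)^{-d}e^{\eps d/2}/v$. This gives (a) for large $d$. Put $\Delta^2=1-2h$. Since $\Xi_1$ contains no bad pair, (b) follows from \eqref{eq:mean}. Taking $i=j$ in (b) shows that $\Delta^2\ge\eta/2$, so $\Delta$ and $r_*$ are positive.

For (c), let $B=B(z,r_*)$ and $B'=B(z,1/\sqrt2)$. If $\alpha\in\Xi_1$ and $y(\alpha)\in B$, then
\[
\Ex|X_t(\alpha)-z|^2=|y(\alpha)-z|^2+w(\alpha)\le\tfrac12-\tfrac3{40}\eta .
\]
By Markov's inequality, $X_t(\alpha)\in B'$ with probability at least $3\eta/20$. When $g$ has law $\gamma$, the point $X_t(i,g)$ is uniform on $U_i$. Hence Lemma~\ref{lem:pieces} gives
\[
\frac{3\eta}{20}\cdot\frac\eta{10}\sum_{i\in I}\kappa_i(B)\le\sum_{i\in I}\frac{|U_i\cap B'|}{|U_i|}\le2e^{\eps d/2},
\]
and (c) follows for large $d$.
\end{proof}

\section{From clusters to blocks}\label{sec:extraction}

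The sets $C_i$ would form a block set at scale $\Delta$ if all distinct indices were far. We show that few pairs are close. The first step is to compare $\Delta$ with the size of a cluster.

\begin{lemma}\label{lem:scale}
$\Delta^2\le5.6\,\rho_*^2$.
\end{lemma}

\begin{proof}
Put $R=\Delta/\sqrt2$. Fix $z\in\R^d$, and let $J$ be the set of $j\in I$ with $\operatorname{dist}(z,C_j)\le R$. We claim that
\begin{equation}\label{eq:mult}
|J|\le e^{5\eps d}.
\end{equation}
Suppose $J$ contains $k$ pairwise far indices, and choose points $y_1,\ldots,y_k\in B(z,R)$ in the corresponding clusters. By (b),
\[
k(k-1)(\Delta^2+\eta/4)\le\sum_{p,q}|y_p-y_q|^2\le2k^2R^2=k^2\Delta^2,
\]
so $k\le1+4/\eta$. Put $k_0=\lfloor4/\eta\rfloor+2$. Among any $k_0$ elements of $J$, repetitions allowed, two are close. Consequently, two independent samples from any probability distribution on $J$ are close with probability at least $k_0^{-2}$.

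Assume that $J$ is nonempty. The measure $\mu=\sum_{j\in J}\kappa_j$ is supported in $B(z,2)$, since the clusters have diameter at most $\Delta$. Lemma~\ref{lem:regular} gives a ball $B(m,r)$ with $\mu(B(m,r))\ge e^{-4\eps d}|J|$ on which the normalized restriction of $\mu$ is regular.

Sample two independent points from this restriction, each together with the index $j$ of the summand it comes from. With probability at least $k_0^{-2}$ the indices are close, and then the squared distance is at most $\Delta^2-\eta/2$. By \eqref{eq:conc}, the squared distance is within $\eta/10$ of $2r^2$ with probability $1-o(1)$. Therefore $2r^2\le\Delta^2-2\eta/5$, that is, $r\le r_*$. Now (c) gives $e^{-4\eps d}|J|\le e^{\eps d}$, proving \eqref{eq:mult}.

By (a) and the Brunn--Minkowski inequality, $|C_i+B(0,R)|\ge(\rho_*+R)^dV_d$. These sets lie in a cube of side $L+2$ and cover each point at most $e^{5\eps d}$ times. Since
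\begin{equation}\label{eq:count}
|I|\ge\frac{\eta}{120d}\cdot\frac{a^dL^d}{\rho^dV_d},
\end{equation}
taking $d$th roots gives
\[
a(1-2\eps)\Bigl(1+\frac R{\rho_*}\Bigr)\le e^{5\eps}+o(1).
\]
With $a\ge0.38$ and $\eps\le10^{-3}$, this yields $R\le1.66\,\rho_*$. Hence $\Delta^2=2R^2\le5.6\,\rho_*^2$.
\end{proof}

\begin{lemma}\label{lem:degree}
Each $i\in I$ is close to at most $100e^{\eps d}$ elements of $I$, including itself.
\end{lemma}

\begin{proof}
Let $b_i$ be the mean of $\kappa_i$, and let $j\in I$ be close to $i$. By (a), (b), and Lemmas~\ref{lem:santalo} and~\ref{lem:scale},
\[
\int|y-b_i|^2\,d\kappa_j(y)\le\Delta^2-(3-o(1))\rho_*^2
\le\frac{\Delta^2}2-(0.2-o(1))\rho_*^2\le\frac{\Delta^2}2-0.006 .
\]
On the other hand, $\Delta^2/2-0.001\le r_*^2\le1/2$. Markov's inequality gives $\kappa_j(B(b_i,r_*))\ge1/100$. Sum over $j$ and apply (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
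By Lemma~\ref{lem:degree}, a greedy choice gives a set $I'\subset I$ of pairwise far indices with $|I'|\ge e^{-\eps d}|I|/100$. By (b) and $\Delta\le1$, the sets $\Delta^{-1}C_i$ with $i\in I'$ have diameters at most $1-\eta/10$ and mutual distances at least $1+\eta/10$. They lie in a cube of side $L/\Delta$.

Repeat them with period $L'=L/\Delta+2$. The isodiametric inequality and (a) give $\Delta\ge2\rho_*\ge0.36$, so $L'\le3d^2$. By (a) and \eqref{eq:count}, the resulting block set has density at least
\[
\frac{|I'|\,\rho_*^dV_d}{(L+2)^d}
\ge\frac{\eta}{12000\,d}\,e^{-\eps d}(1-2\eps)^da^d\Bigl(\frac L{L+2}\Bigr)^d
\ge(1-4\eps)^dm_1(\E^d)
\]
for large $d$. Take $\eta'=\eta/10$.
\end{proof}

\section{Arbitrary colorings}\label{sec:colorings}

\subsection{The transfer}

This subsection contains no new idea. It follows \cite{OpenAI} and \cite[Sections~2 and~6]{HHL}; see also \cite{Davies1,KKV}. Let $\F$ be the field of real algebraic numbers and let $K=\mathrm{SO}(2,\F)$. Let $D$ be the compact dual of the discrete group $\F^2$. Let $C\subset D$ be the Borel subgroup of characters $z\mapsto e^{i\xi\cdot z}$ with $\xi\in\R^2$.

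\begin{theorem}[{\cite[Theorem~2.3]{OpenAI}}]\label{thm:rigidity}
If a Borel probability measure on $D$ is invariant under $K$ and gives $C$ measure zero, then it is Haar measure.
\end{theorem}

\begin{proposition}\label{prop:transfer}
If $d$ is even, then $m_1(\E^d)\ge1/\chi(\E^d)$.
\end{proposition}

\begin{proof}
Write $d=2n$ and $k=\chi(\E^d)$. The group $\F^d\rtimes K^n$ is solvable, hence amenable. It therefore preserves a probability measure on the nonempty compact space of $k$-colorings of $\F^d$ with no monochromatic $\ell_2$. Choose a color that appears at the origin with probability $p\ge1/k$, and let $f$ be the indicator of this event. The translations $T_z$, $z\in\F^d$, act unitarily on $L^2$, and $\langle f,T_zf\rangle=0$ for $|z|=1$.

Let $\mathcal H$ be the closed subspace of those $\psi\in L^2$ with $\|T_z\psi-\psi\|_2\to0$ as $z\to0$. By Bochner's theorem, $\mathcal H$ is the spectral subspace corresponding to $C^n\subset D^n$. Let $q$ be the orthogonal projection of $f$ onto $\mathcal H$. This subspace contains the constants and is closed under truncation of real functions to $[0,1]$. Hence $0\le q\le1$, and $q$ has mean $p$.

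The spectral measure $\lambda$ of $f$ is invariant under $K^n$. Split $D^n\setminus C^n$ according to the first coordinate $j$ that lies outside $C$. Apply Theorem~\ref{thm:rigidity} to the slices over Borel sets in the other coordinates. It shows that the $j$th part of $\lambda$ is the product of Haar measure in coordinate $j$ with a measure on the other coordinates. Its Fourier transform thus vanishes at every $z\in(\F^2)^n$ whose $j$th component is nonzero.

So $\langle q,T_zq\rangle=\langle f,T_zf\rangle=0$ for all unit vectors $z\in\F^d$ with $n$ nonzero components. These vectors are dense in the unit sphere. The action on $\mathcal H$ extends continuously to $\R^d$, and therefore $\langle q,T_uq\rangle=0$ for every unit vector $u$.

Choose a jointly measurable version $H(x,\omega)\in[0,1]$ of $x\mapsto T_xq$, and put $A_\omega=\{x:H(x,\omega)>0\}$. By Fubini's theorem, for almost every $\omega$ the pairs $(x,u)\in\R^d\times\mathbb S^{d-1}$ with $x,x+u\in A_\omega$ form a null set. By Fatou's lemma, one such $A_\omega$ has upper density at least $p$.

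The set of Lebesgue density points of this $A_\omega$ is avoiding, by Falconer's argument \cite{Falconer}. Indeed, suppose that two density points $x_0,x_1$ are at distance one. The pairs $(x,u)$ with $x\in B(x_0,r)$ and $x+u\in B(x_1,r)$ have measure at least $cr^{2d-1}$. On this set, the images of the measure under $x$ and under $x+u$ have densities $O(r^{d-1})$. So the pairs with an endpoint outside $A_\omega$ have measure $o(r^{2d-1})$ as $r\to0$, a contradiction.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
Since $\eps$ is arbitrary, the first assertion follows from Proposition~\ref{prop:structure}.

For the upper bound on $\chi$, let $S$ be the periodic block set given by that proposition, and let $\delta$ be its density. The $\eta'/3$-neighborhood of $S$ is avoiding. The torus $\R^d/L'\mathbb Z^d$ has an $\eta'/3$-net of size $P$, where $\log P=O(d\log d)$. With positive probability, $\lceil\delta^{-1}\log P\rceil+1$ independent random translates of $S$ cover this net. Their neighborhoods then cover space. Thus
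\[
\chi(\E^d)\le O(d\log d)\,(1-4\eps)^{-d}/m_1(\E^d).
\]

For even $d$, the lower bound on $\chi$ is Proposition~\ref{prop:transfer}. For odd $d$, take the product of the block set in dimension $d-1$ with $2\mathbb Z+[0,\eta']$. This is again a block set, so
\[
m_1(\E^d)\ge\frac{\eta'}2(1-4\eps)^{d-1}m_1(\E^{d-1})\ge\frac{\eta'(1-4\eps)^{d-1}}{2\chi(\E^d)},
\]
where we used Proposition~\ref{prop:transfer} and $\chi(\E^{d-1})\le\chi(\E^d)$. Letting $\eps\to0$ gives $\chi(\E^d)=e^{o(d)}/m_1(\E^d)$, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codes}]
The inequality follows from Theorem~\ref{thm:block} and Proposition~\ref{prop:upper}. For $\theta=\pi/3$ it reads $\chi(\E^d)\ge(3-o(1))^d/\tau_{d+1}$. Under the stated hypothesis, the right side is $(3\sqrt3/2-o(1))^d$. The matching upper bound follows from Theorem~\ref{thm:block} and Proposition~\ref{prop:lower}.
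\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Kabatiansky and Levenshtein \cite{KL} proved that, for fixed $0<\theta<\pi/2$,
\[
\frac1d\log M(d,\theta)\le(1+u)\log(1+u)-u\log u+o(1),\qquad u=\frac{1-\sin\theta}{2\sin\theta}.
\]
Take $\sin\theta=150/151$, so that $u=1/300$ and $\cos\theta=\sqrt{301}/151$. Then
\[
1+\csc(\theta/2)>2.5032,\qquad(1+u)\log(1+u)-u\log u<0.02236,
\]
and $2.5032\,e^{-0.02236}>2.4478$. By Proposition~\ref{prop:upper}, $b(\E^d)\le2.4478^{-d}$ for large $d$. Both bounds now follow from Theorem~\ref{thm:block}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blue}]
We use Szlam's argument \cite{Szlam}. Suppose a coloring has no red $\ell_2$ and no blue translate of $\{p_1,\ldots,p_k\}$. Assign to each point $x$ the least $i$ for which $x+p_i$ is red. This $k$-coloring has no monochromatic $\ell_2$, so $k\ge\chi(\E^d)>2.447^d$.
\end{proof}

\section{Finite graphs and open problems}

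Although the proof is analytic, Theorem~\ref{thm:main} has a finite consequence.

\begin{corollary}
For all sufficiently large $d$, there is a finite unit-distance graph in $\E^d$ whose chromatic number exceeds $2.447^d$.
\end{corollary}

\begin{proof}
By compactness, if every finite subgraph of a graph is $k$-colorable, then so is the graph. Apply this with $k=\lfloor2.447^d\rfloor$.
\end{proof}

Our results leave a gap between the bases $2.447$ and $2.598\ldots$, and they do not show that a limiting base exists. By Theorem~\ref{thm:block}, the first problem below is now a question about block sets.

\begin{problem}
Does $\chi(\E^d)^{1/d}$ converge, and is the limit $3\sqrt3/2$?
\end{problem}

\begin{problem}
Is $m_1(\E^d)=b(\E^d)$ for every $d\ge2$?
\end{problem}

\begin{problem}
Is there an explicit family of unit-distance graphs in $\E^d$ with chromatic number at least $2^d$?
\end{problem}

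\end{document}
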